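\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{convention}{Convention}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label=\rm(\roman*)}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\g}{\mathfrak g}\newcommand{\de}{\mathfrak d}
\newcommand{\D}{\mathscr D}\newcommand{\dd}{\mathcal D}
\newcommand{\CO}{\mathscr C^0_{\g}}\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}\newcommand{\M}{\mathcal M}
\newcommand{\hB}{\widehat B(\infty)}
\newcommand{\bb}{\mathbf b}\newcommand{\bc}{\mathbf c}
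\newcommand{\ep}{\varepsilon}
\newcommand{\te}{\tilde e}\newcommand{\tf}{\tilde f}
\newcommand{\tE}{\widetilde E}\newcommand{\tF}{\widetilde F}
\newcommand{\Orb}{\mathbb O}
\newcommand{\hc}{\mathbin{\nabla}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\KS}{KS}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\soc}{soc}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tp}{top}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\lo}{lo}\DeclareMathOperator{\hi}{hi}

\title[Extended crystals and generic complexes]{Extended crystals, generic complexes and simple modules over quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Extended crystal, Hernandez--Leclerc category, Preprojective algebra, R-matrix, Spherical twist}

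\begin{document}

\begin{abstract}
We identify the extended crystal $\hB$ of a symmetric Kac--Moody algebra with the set of irreducible components of the moduli of objects of a $2$-Calabi--Yau triangulated category. Generic cones define a product on this set. The extended crystal operators are products with spherical objects, and spherical twists are automorphisms of the product.

For a quantum affine algebra of any type, each simple module in the Hernandez--Leclerc category thus corresponds to a generic complex, and the dual corresponds to the shift. For any two simple modules $M$ and $N$, real or not, we prove that the R-matrix invariants $\de(\D^kM,N)$ and the generic extension groups of the two complexes have the same first and last non-zero degrees. It follows that the tensor product of a strongly unmixed pair has a simple head, given by the generic cone, and that it is simple exactly when the generic $\Ext^1$ vanishes.
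\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $U_q'(\g)$ be a quantum affine algebra and let $\CO$ be its Hernandez--Leclerc category \cite{HL10}. Given simple modules $M$ and $N$, one would like to know when $M\otimes N$ is simple, and what its head $M\hc N$ is. These questions are tied to the integer $\de(M,N)$ of \cite{KKOP20}, which counts poles of the normalized R-matrices. More generally they are tied to the sequence $\de(\D^kM,N)$ $(k\in\Z)$, where $\D$ is the right dual. Most known results rest on the theorem of \cite{KKKO15} that the head is simple when one factor is \emph{real}, that is, has a simple tensor square. Much less is known when neither factor is real.

In symmetric type, the crystal $B(\infty)$ has an algebraic realization by simple modules over quiver Hecke algebras \cite{LV}. It also has a geometric realization by irreducible components of Lusztig's nilpotent varieties \cite{KS}. Aizenbud and Lapid \cite{AL} defined a product on these components by taking generic extensions. Lapid and M\'inguez \cite{LM1}, following Geiss and Schr\"oer \cite{GS}, conjectured that in type $A$ this geometry governs products of simple modules. Recent results in type $A$ with one rigid factor are in \cite{LM2,Dr}, and a cluster-theoretic approach to pole orders is in \cite{CFM}.

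Kashiwara and Park \cite{KP} found the analogue for $\CO$ of the algebraic realization. They introduced the \emph{extended crystal} $\hB$, a restricted product of copies of $B(\infty)$ indexed by $\Z$. They proved that it parametrizes the simple modules of $\CO$, and that its operators are given by heads of tensor products with certain root modules. The parametrization depends on a complete duality datum, and the operators are defined by a comparison of two neighbouring factors.

\smallskip
In this paper we construct the geometric realization of $\hB$ and apply it to arbitrary pairs of simple modules. Let $\K$ be the $2$-Calabi--Yau category attached to a symmetric generalized Cartan matrix. It is generated by spherical objects $S_i$, and its standard heart consists of the nilpotent modules over the preprojective algebra. Our results are the following.
\begin{enumerate}
\item The set $\Irr\K$ of irreducible components of the moduli of objects of $\K$ is in bijection with $\hB$ (Theorem \ref{thm:comp}). Its definition does not refer to a t-structure.
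\item A generic cone between generic objects is generic, so $\Irr\K$ carries a product $*$ (Theorem \ref{thm:cone}). Every Galois-stable t-structure gives a PBW-type factorization of $\hB$ (Theorem \ref{thm:tstr}).
\item The extended crystal operators are
\[
\tF_{i,k}(\X)=S_i[k]*\X,\qquad \tE_{i,k}(\X)=\X*S_i[k+1],
\]
and the spherical twists induce the braid group action on $\hB$ (Theorems \ref{thm:crystal} and \ref{thm:twist}).
\item For any two simple modules of $\CO$, the geometry determines the largest and the smallest $k$ with $\de(\D^kM,N)\ne0$ (Theorem \ref{thm:main}).
\end{enumerate}

Here is a more detailed account. For a complex $X$ over $\C$, the derivations of the field $\C$ give a Kodaira--Spencer subspace of the symplectic space $\Ext^1(X,X)$. We call $X$ \emph{generic} if this subspace has half the dimension. With this definition, the invariance under twists is formal, and the statement on cones reduces to the symplectic reduction of a Lagrangian subspace.

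Now let $U_q'(\g)$ be of any type, twisted or untwisted. Each simple module $M$ of $\CO$ gives a component $\X(M)$, and $\X(\D M)=\X(M)[1]$. A reflection of the duality datum changes $\X(M)$ by a spherical twist. Let $\ext^n$ denote the generic dimension of $\Ext^n$. Theorem \ref{thm:main} says that, for all simple $M$ and $N$, the functions
\[
k\longmapsto \de(\D^kM,N)\qquad\text{and}\qquad k\longmapsto \ext^{1-k}\bigl(\X(M),\X(N)\bigr)
\]
have supports with the same convex hull, and have the same alternating sum.

Recall that $(M,N)$ is \emph{strongly unmixed} if $\de(\D^kM,N)=0$ for all $k\ge1$. We deduce that every such pair can be separated by a suitable duality datum. Consequently $M\otimes N$ has a simple head,
\[
\X(M\hc N)=\X(M)*\X(N),
\]
and $M\otimes N$ is simple if and only if $\ext^1(\X(M),\X(N))=0$ (Corollary \ref{cor:unmixed}). Neither factor is assumed to be real. We also characterize the simple modules that come from a quiver Hecke algebra through some complete duality datum (Corollary \ref{cor:heart}).

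These results suggest the following form of the Lapid--M\'inguez conjecture for the whole category $\CO$.

\begin{conjecture}
For all simple $M,N\in\CO$, we have $\de(M,N)=\ext^1(\X(M),\X(N))$, and the simple module attached to $\X(M)*\X(N)$ is a quotient of $M\otimes N$.
\end{conjecture}

We do not prove this conjecture. For two arbitrary simple modules we locate the extreme non-zero terms of the sequence $\de(\D^kM,N)$, but in general we do not compute the terms.

Several ingredients have precursors. Theorem \ref{thm:cone} is a derived version of the main construction of \cite{AL}. For modules, reflection functors and torsion pairs were related to $B(\infty)$ in \cite{BK,BKT}, and the proof of Theorem \ref{thm:tstr} follows the idea of Mukai's lemma \cite{Mu}. Objects of $2$-Calabi--Yau categories were described through their cohomology and $\Ext^2$-classes in \cite{IU}. The braid group action on $\hB$ is due to Park \cite{Pa} in finite type; see \cite{KKOPb} for the general case. The idea of shrinking the cohomological range of a complex by twists, used in Lemma \ref{lem:descent}, appears in \cite{BDL,HW}.

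\smallskip
Section \ref{sec:pre} collects the results that we quote. Section \ref{sec:generic} develops generic objects and their product. Section \ref{sec:real} identifies the crystal operators and the twists. Section \ref{sec:simple} attaches complexes to simple modules, and Section \ref{sec:inv} treats the invariants of arbitrary pairs.

\section{Preliminaries}\label{sec:pre}

\begin{convention}\
\begin{enumerate}
\item Varieties are defined over $\Qb$, and points are complex points. We write $\Gal=\mathrm{Aut}(\C/\Qb)$, and $\Der$ for the $\C$-vector space of derivations of the field $\C$. Both act on coordinates.
\item A point $v$ is a \emph{generic point} of the smallest closed $\Qb$-variety $Y$ that contains it. Any two generic points of $Y$ are conjugate under $\Gal$, and $T_vY=\{\theta v\mid\theta\in\Der\}$ has dimension $\dim Y$.
\item Let $F\subset\C$ be a countable field. A vector of a space defined over $F$ is \emph{generic over $F$} if its coordinates are algebraically independent over $F$. Any derivation $F\to\C$ then extends to $\C$ with prescribed values on these coordinates.
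\end{enumerate}
\end{convention}

\subsection{Extended crystals}
Let $(a_{ij})_{i,j\in I}$ be a symmetric generalized Cartan matrix. We use the standard notation for $B(\infty)$ and its star structure, and write $\mathsf 1$ for its highest element.

The set $\hB$ consists of the sequences $\bb=(b_k)_{k\in\Z}$ in $B(\infty)$ with $b_k=\mathsf 1$ for almost all $k$. Put $\wt\bb=\sum_k(-1)^k\wt b_k$ and $(\mathrm D\bb)_k=b_{k-1}$. The operators of \cite[\S4]{KP} act as follows.
\begin{itemize}
\item $\tF_{i,k}$ applies $\tf_i$ to $b_k$ if $\ep_i(b_k)\ge\ep_i^*(b_{k+1})$, and applies $\te_i^*$ to $b_{k+1}$ otherwise.
\item $\tE_{i,k}$ applies $\te_i$ to $b_k$ if $\ep_i(b_k)>\ep_i^*(b_{k+1})$, and applies $\tf_i^*$ to $b_{k+1}$ otherwise.
\end{itemize}

For $b$ with $\ep_i^*(b)=0$, the Saito reflection \cite{Sa} is $\sigma_i(b)=\tf_i^{*\,\varphi_i(b)}\te_i^{\max}b$. It satisfies $\ep_i(\sigma_ib)=0$. We define $\mathsf R_i\colon\hB\to\hB$ by
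\begin{equation}\label{eq:R}
(\mathsf R_i\bb)_k=\tf_i^{\,\ep_i^*(b_{k+1})}\,\sigma_i\bigl(\te_i^{*\max}b_k\bigr).
\end{equation}
Up to conventions, these are the operators of \cite{Pa}.

\subsection{Nilpotent varieties}
Consider the graph on $I$ with $-a_{ij}$ edges between $i\ne j$. Let $H$ be its set of oriented edges $h\colon s(h)\to t(h)$, and let $\bar h$ be the reverse of $h$. Choose signs with $\epsilon(\bar h)=-\epsilon(h)$.

For an $I$-graded space $V$, the space $\mathbf E(V)=\bigoplus_h\Hom(V_{s(h)},V_{t(h)})$ is symplectic. Let $\Lambda(V)$ be the set of nilpotent $x\in\mathbf E(V)$ such that $\sum_{s(h)=i}\epsilon(h)x_{\bar h}x_h=0$ for all $i$. Its points are the nilpotent modules over the preprojective algebra $\Pi$. By \cite[Theorems 12.3 and 12.9]{Lu}, it is a Lagrangian subvariety, of pure dimension $\frac12\dim\mathbf E(V)$.

Let $S_i$ be the simple module at $i$. For a module $U$, let $\soc_iU$ be its largest submodule that is a sum of copies of $S_i$, and let $\tp_iU=U/\rad_iU$ be its largest such quotient. A module is \emph{generic} if it is isomorphic to a generic point of an irreducible component of some $\Lambda(V)$.

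\begin{theorem}[{\cite[\S5]{KS}}]\label{thm:KS}
The irreducible components of the varieties $\Lambda(V)$ can be labelled bijectively as $\Lambda_b$ $(b\in B(\infty))$, with $\wt b=-\underline{\dim}\,V$, so that the following holds for a generic module $U$ with label $b$.
\begin{enumerate}
\item $\dim\soc_iU=\ep_i(b)$, and $U/\soc_iU$ is generic with label $\te_i^{\max}b$.
\item $\dim\tp_iU=\ep_i^*(b)$, and $\rad_iU$ is generic with label $\te_i^{*\max}b$.
\end{enumerate}
\end{theorem}

Our labelling is normalized, using the involution $*$, so that $\ep_i$ measures the socle.

\begin{lemma}\label{lem:step}
Let $U$ and $U'$ be generic modules with labels $b$ and $b'$.
\begin{enumerate}
\item If there is an exact sequence $0\to S_i\to U'\to U\to0$, then $b'=\tf_ib$.
\item If there is an exact sequence $0\to U\to U'\to S_i\to0$, then $b'=\tf_i^*b$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), $\soc_iU'$ is the preimage of $\soc_iU$, because $S_i$ has no self-extension. By Theorem \ref{thm:KS}, $\ep_i(b')=\ep_i(b)+1$ and $\te_i^{\max}b'=\te_i^{\max}b$. The proof of (ii) is dual.
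\end{proof}

\subsection{Invariants of simple modules}
For $\CO$ we follow the conventions of \cite[\S2]{KP}. The functor $\D$ is an exact anti-equivalence that reverses tensor products. The duality morphisms are $M\otimes\D M\to\mathbf 1$ and $\mathbf 1\to\D M\otimes M$. For simple $M$ and $N$, we denote by $\mathbf r_{M,N}\colon M\otimes N\to N\otimes M$ the R-matrix, which is non-zero.

\begin{prop}[{\cite[\S\S3--4]{KKOP20}}]\label{prop:inv}
Let $M,N,M_1,M_2$ be simple modules.
\begin{enumerate}
\item $\de(M,N)=\de(N,M)=\de(\D M,\D N)\in\Z_{\ge0}$.
\item $\de(M,N)=0$ if and only if $\mathbf r_{N,M}\circ\mathbf r_{M,N}\ne0$. In that case $\mathbf r_{M,N}$ is an isomorphism.
\item Put $\Lambda^\infty(M,N)=\sum_k(-1)^k\de(\D^kM,N)$. If $M$ is a subquotient of $M_1\otimes M_2$, then
\begin{align*}
\de(M,N)&\le\de(M_1,N)+\de(M_2,N),\\
\Lambda^\infty(M,N)&=\Lambda^\infty(M_1,N)+\Lambda^\infty(M_2,N).
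\end{align*}
\end{enumerate}
\end{prop}

\subsection{Duality data}
Let $\dd=\{L_i\}_{i\in I}$ be a complete duality datum of $\CO$ \cite[Definition 3.4]{KP}. Its Cartan matrix is of finite $ADE$ type. The Schur--Weyl functor labels the simple modules of the subcategory $\mathscr C_\dd$ as $\mathcal L(b)$ $(b\in B(\infty))$. For $\bb\in\hB$, set
\[
\mathsf P(\bb)=\cdots\otimes\D\mathcal L(b_1)\otimes\mathcal L(b_0)\otimes\D^{-1}\mathcal L(b_{-1})\otimes\cdots .
\]
The next statement combines results of \cite{KKOP24} and \cite{KP}. See Theorems 3.1, 3.7, 5.9, 6.3 and Proposition 5.5 of \cite{KP}.

\begin{theorem}\label{thm:KP}\
\begin{enumerate}
\item $\de(\D^k\mathcal L(b),\mathcal L(b'))=0$ for $|k|\ge2$, and $\Lambda^\infty(\mathcal L(b),\mathcal L(b'))=-(\wt b,\wt b')$.
\item $\mathsf P(\bb)$ has a simple head $\Phi_\dd(\bb)$, which occurs once as a composition factor. The map $\Phi_\dd$ is a bijection from $\hB$ to the set of classes of simple modules, and $\Phi_\dd(\mathrm D\bb)=\D\Phi_\dd(\bb)$.
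\item $\Phi_\dd(\tF_{i,k}\bb)=\D^kL_i\hc\Phi_\dd(\bb)$ and $\Phi_\dd(\tE_{i,k}\bb)=\Phi_\dd(\bb)\hc\D^{k+1}L_i$.
\item $\de(L_i,\Phi_\dd(\bb))$ is equal to
\begin{equation}\label{eq:d}
\max\{\ep_i(b_0),\ep_i^*(b_1)\}+\max\{\ep_i(b_{-1}),\ep_i^*(b_0)\}+\langle h_i,\wt b_0\rangle .
\end{equation}
\end{enumerate}
\end{theorem}

We write $\bb_\dd(M)=\Phi_\dd^{-1}(M)$.

A reduced word $\mathbf i=(i_1,\dots,i_\ell)$ for the longest element of the Weyl group determines the affine cuspidal modules $\mathsf S_m$ $(m\in\Z)$. They satisfy $\mathsf S_1=L_{i_1}$ and $\mathsf S_{m+\ell}=\D\mathsf S_m$. Each simple module is the head of
\begin{equation}\label{eq:std}
\cdots\otimes\mathsf S_2^{\otimes a_2}\otimes\mathsf S_1^{\otimes a_1}\otimes\mathsf S_0^{\otimes a_0}\otimes\cdots
\end{equation}
for a unique finitely supported sequence $(a_m)$, and each such product has a simple head \cite[Theorem 6.10]{KKOP24}.

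The reflection $\mathscr S_i\dd$ is obtained by replacing $L_i$ with $\D L_i$, and $L_j$ with $L_i\hc L_j$ when $a_{ij}=-1$. By \cite[\S5.3 and \S6.1]{KKOP24}, $\mathscr S_i$ permutes the complete duality data. Moreover, the cuspidal modules of $\mathscr S_{i_1}\dd$ for the word $\mathbf i'=(i_2,\dots,i_\ell,i_1^*)$ are $\mathsf S'_m=\mathsf S_{m+1}$. Here $\alpha_{i^*}=-w_0\alpha_i$.

\begin{lemma}[{cf.\ \cite{Pa}}]\label{lem:refl}
For every simple module $M$, we have $\bb_{\mathscr S_i\dd}(M)=\mathsf R_i\bb_\dd(M)$.
\end{lemma}
\begin{proof}
Write $\bb=\bb_\dd(M)$ and $\bb'=\bb_{\mathscr S_i\dd}(M)$. Take $\mathbf i$ with $i_1=i$, and let $(a_m)$ be as in \eqref{eq:std}. Cuspidal decompositions over the quiver Hecke algebra are given by Lusztig data \cite{Ka}. So $(a_{k\ell+1},\dots,a_{k\ell+\ell})$ is the $\mathbf i$-Lusztig datum of $b_k$, and $(a_{k\ell+2},\dots,a_{k\ell+\ell+1})$ is the $\mathbf i'$-Lusztig datum of $b'_k$.

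If $b$ has $\mathbf i$-datum $(c_1,\dots,c_\ell)$, then $c_1=\ep_i^*(b)$, and $\tf_i^{\,c}\sigma_i(\te_i^{*\max}b)$ has $\mathbf i'$-datum $(c_2,\dots,c_\ell,c)$ by \cite{Sa}. Since $a_{k\ell+\ell+1}=\ep_i^*(b_{k+1})$, we obtain \eqref{eq:R}.
\end{proof}

\section{Generic objects}\label{sec:generic}

In this section and the next, the symmetric generalized Cartan matrix is arbitrary.

\subsection{The $2$-Calabi--Yau category}
Let $A$ be the zigzag algebra \cite{HK}. It has a basis consisting of
\begin{itemize}
\item orthogonal idempotents $e_i$ in degree $0$,
\item the elements $h\in e_{t(h)}Ae_{s(h)}$ $(h\in H)$ in degree $1$,
\item elements $w_i\in e_iAe_i$ in degree $2$.
\end{itemize}
We have $\bar hh=\epsilon(h)w_{s(h)}$, and all other products of basis elements of positive degree vanish. Put $S_i=e_iA$.

We consider graded right modules $P=\bigoplus_{k,i}V_{k,i}\otimes S_i[k]$, where the $V_{k,i}$ are coordinate spaces, almost all zero. Let $E^n(P,P')$ be the space of $A$-linear maps of degree $n$. The supertrace, followed by the functional $w_i\mapsto1$, gives perfect graded-symmetric pairings
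\[
E^n(P,P')\times E^{2-n}(P',P)\to\C,\qquad(f,g)\mapsto\tr(fg).
\]
In particular $E^1(P):=E^1(P,P)$ is a symplectic space.

A \emph{twisted complex} is a pair $X=(P,d)$ with $d\in E^1(P)$ and $d^2=0$, such that $d$ strictly lowers some finite filtration of $P$ by direct summands. Let $\K$ be the homotopy category of twisted complexes. It is the perfect derived category of $A$. The pairing gives $\Ext^n(X,X')\simeq\Ext^{2-n}(X',X)^*$.

Let $\mathrm Z^1(X)$ and $\mathrm B^1(X)$ be the cocycles and coboundaries of $[d,-]$ in $E^1(P)$. Since $\tr$ kills supercommutators, we have $\mathrm Z^1(X)=\mathrm B^1(X)^\perp$. Hence
\begin{equation}\label{eq:ext1}
\dim\Ext^1(X,X)=\dim E^1(P)-2\dim\mathrm B^1(X).
\end{equation}

Put $V_k=\bigoplus_iV_{k,i}$. According to the degree in $A$, an element of $E^1(P)$ is a sum $\partial+x+\eta$, with components
\[
\partial_k\in\Hom_I(V_k,V_{k-1}),\qquad x_k\in\mathbf E(V_k),\qquad\eta_k\in\Hom_I(V_k,V_{k+1}).
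\]
We absorb into $x_k$ the sign that comes from the shift. The symplectic form pairs the $\partial$-part with the $\eta$-part, and it is the usual form, up to sign, on each $\mathbf E(V_k)$.

A twisted complex is \emph{minimal} if $\partial=0$. When $\partial=0$, the equation $d^2=0$ consists of the preprojective relations for the $x_k$, and the filtration exists exactly when all $x_k$ are nilpotent. So the minimal twisted complexes on $P$ form the variety
\begin{equation}\label{eq:M}
\M(P)=\prod_k\Lambda(V_k)\times\prod_k\Hom_I(V_k,V_{k+1}).
\end{equation}
By Lusztig's theorem it is Lagrangian in $E^1(P)$, of pure dimension $\frac12\dim E^1(P)$. It is stable under the connected group $G(P)$ of units of $E^0(P,P)$.

We use the following standard facts \cite{Sch}. Every object of $\K$ is isomorphic to a minimal one, which is unique up to conjugation. The category $\K$ has a bounded t-structure whose heart consists of the minimal complexes with $V_k=0$ for $k\ne0$. This heart is the category of nilpotent $\Pi$-modules. We write $H_k=H^{-k}$. For a minimal complex, $H_k(X)=(V_k,x_k)$.

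\subsection{Irreducible components}
Let $X=(P,d)$ and $\theta\in\Der$. Differentiating $d^2=0$ shows that $\theta d$ is a cocycle. Let $\kappa_X(\theta)\in\Ext^1(X,X)$ be its class, and let $\KS(X)$ be the subspace formed by these classes.

If $f\colon X\to X'$ is closed of degree $0$, then differentiating $d'f=fd$ gives $\kappa_{X'}(\theta)f=f\kappa_X(\theta)$ in $\K$. So $\kappa_X$ is compatible with isomorphisms in $\K$.

\begin{definition}
An object $X$ is \emph{generic} if $\dim\KS(X)=\frac12\dim\Ext^1(X,X)$. We write $X\sim X'$ if $X'$ is isomorphic to a $\Gal$-conjugate of $X$. The set of classes of generic objects under $\sim$ is denoted by $\Irr\K$.
\end{definition}

Let $Y(X)$ be the smallest $G(P)$-stable closed subvariety of $E^1(P)$ that contains $d$. If $g\in G(P)$ is generic over $\Qb(d)$, then $gdg^{-1}$ is a generic point of $Y(X)$.

\begin{lemma}\label{lem:dim}
For every twisted complex $X=(P,d)$, we have
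\[
\tfrac12\dim E^1(P)-\dim Y(X)=\tfrac12\dim\Ext^1(X,X)-\dim\KS(X).
\]
\end{lemma}
\begin{proof}
With $g$ as above,
\[
\theta(gdg^{-1})=g\bigl(\theta d+[g^{-1}\theta g,d]\bigr)g^{-1}.
\]
The value $\theta g$ can be prescribed freely, whatever the restriction of $\theta$ to $\Qb(d)$. Hence $\dim Y(X)=\dim\KS(X)+\dim\mathrm B^1(X)$. Now use \eqref{eq:ext1}.
\end{proof}

\begin{theorem}\label{thm:comp}\
\begin{enumerate}
\item Every object satisfies $\dim\KS(X)\le\frac12\dim\Ext^1(X,X)$. It is generic if and only if it is isomorphic to a generic point of an irreducible component of some $\M(P)$.
\item If $X$ is generic, then each $H_k(X)$ is a generic module. Taking the labels of these modules gives a bijection $\Irr\K\to\hB$.
\item Let $X=(P,d)$ and $X'=(P,d')$ be twisted complexes. If $X$ is generic and $d\in Y(X')$, then $X\sim X'$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) We may assume that $X$ is minimal. Then $Y(X)$ is an irreducible subvariety of $\M(P)$, which has pure dimension $\frac12\dim E^1(P)$. Both claims follow from Lemma \ref{lem:dim}.

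(ii) By \eqref{eq:M}, the irreducible components of the varieties $\M(P)$ are
\[
\M_\bb=\prod_k\Lambda_{b_k}\times\prod_k\Hom_I(V_k,V_{k+1})\qquad(\bb\in\hB).
\]
A generic point of $\M_\bb$ projects to a generic point of each $\Lambda_{b_k}$. Any two generic points of $\M_\bb$ are conjugate under $\Gal$. So (ii) follows from (i).

(iii) We have $Y(X)\subset Y(X')$. By (i) and Lemma \ref{lem:dim}, $\dim Y(X')\le\frac12\dim E^1(P)=\dim Y(X)$. So these irreducible varieties coincide, and their generic points are conjugate.
\end{proof}

Every object is a specialization of a generic one, by \eqref{eq:M}. Thus (iii) shows that the elements of $\Irr\K$ are the maximal irreducible families of objects, and we call them \emph{components}. We denote by $\X_\bb$ the component with label $\bb$. Clearly $\X_\bb[1]=\X_{\mathrm D\bb}$, and the class of $\X_\bb$ in the Grothendieck group is $-\wt\bb$.

\begin{corollary}
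An object with $\Ext^1(X,X)=0$ is generic, and it is determined up to isomorphism by its label in $\hB$.
\end{corollary}
\begin{proof}
By \eqref{eq:ext1}, the orbit of a minimal model is open and dense in its component.
\end{proof}

\subsection{Generic extensions}
We say that generic objects $X_1$ and $X_2$ are \emph{independent} if
\[
\{(\kappa_{X_1}(\theta),\kappa_{X_2}(\theta))\mid\theta\in\Der\}=\KS(X_1)\oplus\KS(X_2).
\]
This says that $(X_1,X_2)$ is a generic object for the disjoint union of two copies of the graph. Apply Theorem \ref{thm:comp} to that graph. We find that any components $\X_1,\X_2$ have independent representatives. The pair is unique up to isomorphism and simultaneous $\Gal$-conjugation. Using such a pair, we put
\[
\ext^n(\X_1,\X_2)=\dim\Ext^n(X_1,X_2).
\]

\begin{theorem}\label{thm:cone}
Let $X_1,X_2$ be independent representatives of $\X_1,\X_2$, defined over a countable field $F\supset\Qb$. Let
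\[
X_1\longrightarrow X\longrightarrow X_2\overset{e}{\longrightarrow}X_1[1]
\]
be a triangle in which $e$ is generic over $F$. Then $X$ is generic, and its class depends only on $\X_1$ and $\X_2$.
\end{theorem}

We denote this class by $\X_1*\X_2$.

\begin{proof}
Two choices of $e$ are conjugate under $\mathrm{Aut}(\C/F)$. So the class of $X$ does not depend on $e$, and it is unchanged when $F$ is enlarged. Any isomorphism of pairs is defined over a large enough $F$. Together with the uniqueness of independent pairs, this shows that the class depends only on $\X_1$ and $\X_2$.

We may therefore take $X_j=(P_j,d_j)$, where $(d_1,d_2)$ is a generic point of a component of $\M(P_1)\times\M(P_2)$. We take for $e\in E^1(P_2,P_1)$ a generic cocycle over $F$. Then $X=(P,d)$, with
\begin{equation}\label{eq:cone}
P=P_1\oplus P_2,\qquad d=\begin{pmatrix}d_1&e\\0&d_2\end{pmatrix}.
\end{equation}
The space $W=\{(\theta d_1,\theta d_2)\mid\theta\in\Der\}$ is the tangent space of the component. So it is Lagrangian in $E^1(P_1)\oplus E^1(P_2)$. Hence $\widetilde W=W\oplus E^1(P_2,P_1)$ is Lagrangian in $E^1(P)$.

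We claim that
\[
\{\theta d\mid\theta\in\Der\}=\widetilde W\cap\mathrm Z^1(X).
\]
The inclusion $\subset$ is clear. Let $z$ belong to the right-hand side, and choose $\theta$ so that $z$ and $\theta d$ have the same diagonal blocks. Then $z-\theta d$ is a cocycle in $E^1(P_2,P_1)$. Since $e$ is a generic cocycle, there is a derivation $\theta'$ that vanishes on $F$ and satisfies $\theta'e=z-\theta d$. Thus $z=(\theta+\theta')d$, which proves the claim.

So $\KS(X)$ is the image of $\widetilde W\cap\mathrm B^1(X)^\perp$ in $\mathrm B^1(X)^\perp/\mathrm B^1(X)$. The symplectic reduction of a Lagrangian subspace is Lagrangian, so $X$ is generic.
\end{proof}

\subsection{t-structures}
Let $(\mathcal U,\mathcal V)$ be a t-structure on $\K$, written so that $\Hom(\mathcal U,\mathcal V)=0$. Assume that $\mathcal U$ and $\mathcal V$ are stable under $\Gal$. Let $\Irr\mathcal U$ and $\Irr\mathcal V$ be the sets of components whose representatives lie in $\mathcal U$ and $\mathcal V$, respectively.

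\begin{theorem}\label{thm:tstr}
The product $*\colon\Irr\mathcal U\times\Irr\mathcal V\to\Irr\K$ is bijective.
\end{theorem}
\begin{proof}
The factors are recovered as the truncations of the product, so the map is injective.

Let $X$ be generic, with truncation triangle $X_1\to X\to X_2$. Write $X$ in the form \eqref{eq:cone}, with $d_1,d_2$ minimal and $e$ some cocycle. Conjugate by a generic element of $G(P_1)\times G(P_2)$. Then $W=\{(\theta d_1,\theta d_2)\}$ contains $\mathrm B^1(X_1)\oplus\mathrm B^1(X_2)$. It is isotropic, because a subvariety of a Lagrangian variety is isotropic \cite[Proposition 1.3.30]{CG}.

Choose a Lagrangian subspace $W'\supset W$. Then $W'\subset W^\perp\subset\mathrm Z^1(X_1)\oplus\mathrm Z^1(X_2)$. The image of
\[
\bigl(W'\oplus E^1(P_2,P_1)\bigr)\cap\mathrm Z^1(X)
\]
in $\Ext^1(X,X)$ is Lagrangian and contains $\KS(X)$. Since $X$ is generic, it equals $\KS(X)$.

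Let $w\in W'$. Since $\Ext^2(X_2,X_1)\simeq\Hom(X_1,X_2)^*=0$, there is an upper triangular cocycle $z$ with diagonal $w$. By the previous paragraph, $z=\theta d+[d,a]$ for some $\theta\in\Der$ and $a\in E^0(P,P)$.

The block of $a$ from $P_1$ to $P_2$ is then closed. It is exact, because $\Hom(X_1,X_2)=0$. After changing $a$ by a coboundary, we may assume that $a$ is upper triangular. The diagonal blocks now give $w\in W$. So $W=W'$ is Lagrangian.

Thus $X_1$ and $X_2$ are generic and independent. The cocycle $e$ is a specialization of a generic cocycle. By Theorem \ref{thm:comp}(iii), the class of $X$ is the product of the classes of $X_1$ and $X_2$.
\end{proof}

\section{Geometric realization of extended crystals}\label{sec:real}

\subsection{Crystal operators}
The object $S_i$ has no self-extension of degree one. So it is generic, and it is independent of every generic object. We write $S_i$ also for its class.

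\begin{prop}\label{prop:S}
Let $X$ be a generic object with label $\bb$.
\begin{enumerate}
\item There is a morphism $f\colon S_i\to X$ with $H_0(f)\ne0$ if and only if $\ep_i(b_0)>\ep_i^*(b_1)$.
\item There is a morphism $f\colon X\to S_i[1]$ with $H_1(f)\ne0$ if and only if $\ep_i(b_0)<\ep_i^*(b_1)$.
\item The dimension of $\Ext^1(S_i,X)$ is given by \eqref{eq:d}.
\end{enumerate}
\end{prop}
\begin{proof}
Take for $X$ a generic point of $\M_\bb$. The complex $E^\bullet(S_i,P)$ is built from the complexes
\[
C_k\colon\quad V_{k,i}\xrightarrow{\ \mathrm{out}\ }\bigoplus_{s(h)=i}V_{k,t(h)}\xrightarrow{\ \mathrm{in}\ }V_{k,i},
\]
placed in degrees $-k,\,1-k,\,2-k$. In addition, $\eta_k$ maps the first term of $C_k$ to the last term of $C_{k+1}$.

The outer cohomology groups of $C_k$ are $\soc_iH_k(X)$ and $\tp_iH_k(X)$. By the Euler characteristic, the middle one has dimension
\begin{equation}\label{eq:mid}
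\ep_i(b_k)+\ep_i^*(b_k)+\langle h_i,\wt b_k\rangle .
\end{equation}
The map $\eta_k$ induces
\[
\bar\eta_k\colon\soc_iH_k(X)\longrightarrow\tp_iH_{k+1}(X).
\]
No equation is imposed on $\eta_k$ in $\M_\bb$. So $\bar\eta_k$ has the maximal rank $\min\{\ep_i(b_k),\ep_i^*(b_{k+1})\}$.

A vector $v\in V_{0,i}$ extends to a closed map $S_i\to X$ exactly when $\mathrm{out}(v)=0$ and $\eta_0v$ lies in the image of $\mathrm{in}$. This means that $v\in\ker\bar\eta_0$, which gives (i).

Likewise, a linear form $\lambda$ on $V_{1,i}$ extends to a closed map $X\to S_i[1]$ exactly when $\lambda\circ\mathrm{in}=0$ and $\lambda\circ\eta_0$ factors through $\mathrm{out}$. This means that $\lambda$ factors through $\operatorname{coker}\bar\eta_0$, which gives (ii).

Finally, $\Ext^1(S_i,X)$ has a filtration whose quotients are $\ker\bar\eta_{-1}$, the middle cohomology of $C_0$, and $\operatorname{coker}\bar\eta_0$. Their dimensions add up to \eqref{eq:d}.
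\end{proof}

\begin{theorem}\label{thm:crystal}
For all $\bb\in\hB$, $i\in I$ and $k\in\Z$, we have
\[
S_i[k]*\X_\bb=\X_{\tF_{i,k}\bb},\qquad \X_\bb*S_i[k+1]=\X_{\tE_{i,k}\bb}.
\]
\end{theorem}
\begin{proof}
By shifting, we may assume that $k=0$. Let $X$ represent $\X_\bb$.

Consider a triangle $S_i\to X'\to X\overset e\to S_i[1]$ with $e$ generic. By Theorems \ref{thm:cone} and \ref{thm:comp}, all the modules $H_l(X')$ are generic. We have $H_l(X')\simeq H_l(X)$ for $l\ne0,1$, and an exact sequence
\[
0\to H_1(X')\to H_1(X)\xrightarrow{H_1(e)}S_i\to H_0(X')\to H_0(X)\to0 .
\]
By Proposition \ref{prop:S}(ii), $H_1(e)\ne0$ exactly when $\ep_i(b_0)<\ep_i^*(b_1)$. In that case Lemma \ref{lem:step} shows that $b_1$ becomes $\te_i^*b_1$, while $b_0$ is unchanged. Otherwise $b_1$ is unchanged and $b_0$ becomes $\tf_ib_0$. This is the definition of $\tF_{i,0}$.

Next consider a triangle $X\to X''\to S_i[1]\to X[1]$ whose last map is generic. It gives
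\[
0\to H_1(X)\to H_1(X'')\to S_i\to H_0(X)\to H_0(X'')\to0 .
\]
By Proposition \ref{prop:S}(i), the map $S_i\to H_0(X)$ is non-zero exactly when $\ep_i(b_0)>\ep_i^*(b_1)$. In that case $b_0$ becomes $\te_ib_0$. Otherwise $b_1$ becomes $\tf_i^*b_1$. This is the definition of $\tE_{i,0}$.
\end{proof}

\subsection{Spherical twists}
Let $T_iX$ be the cone of the evaluation map $E^\bullet(S_i,X)\otimes S_i\to X$. By \cite{ST}, $T_i$ is an autoequivalence of $\K$ with $T_iS_i\simeq S_i[-1]$, and the $T_i$ satisfy the braid relations up to isomorphism.

\begin{theorem}\label{thm:twist}
The functor $T_i$ induces a permutation of $\Irr\K$ that preserves $*$ and all the numbers $\ext^n$. Moreover $T_i\X_\bb=\X_{\mathsf R_i\bb}$.
\end{theorem}
\begin{proof}
The functor $T_i$ is the tensor product with a dg bimodule defined over $\mathbb Q$. So $T_i(P,d)=(P',\delta+\rho(d))$, where $\rho$ is the linear map by which $T_i$ acts on morphisms, and both $\delta$ and $\rho$ are defined over $\mathbb Q$. Therefore $T_i$ commutes with $\Gal$, and $\kappa_{T_iX}(\theta)=T_i\kappa_X(\theta)$. Being an equivalence, $T_i$ preserves and reflects generic objects, independent pairs and generic morphisms. This proves the first assertion.

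Let $U$ be a generic module with label $b$ such that $\ep_i^*(b)=0$. Then $\Ext^2(S_i,U)=0$, and $\dim\Ext^1(S_i,U)=\varphi_i(b)$ by \eqref{eq:mid}. The defining triangle shows that $T_iU$ is a module, with an exact sequence
\[
0\to U/\soc_iU\to T_iU\to S_i^{\oplus\varphi_i(b)}\to0 .
\]
The left-hand term has no quotient $S_i$, so it is $\rad_iT_iU$. By Theorem \ref{thm:KS}, the generic module $T_iU$ has label $\sigma_i(b)$. Also $\Hom(S_i,T_iU)\simeq\Hom(S_i[1],U)=0$.

Now let $X$ represent $\X_\bb$. Put $U_k=\rad_iH_k(X)$ and $s_k=\ep_i^*(b_k)$. Then $X$ is an iterated extension of the objects $U_k[k]$ and $S_i^{\oplus s_k}[k]$. So $T_iX$ is an iterated extension of
\[
\dots,\quad T_iU_{k+1}[k+1],\quad S_i^{\oplus s_{k+1}}[k],\quad T_iU_k[k],\quad S_i^{\oplus s_k}[k-1],\quad\dots,
\]
listed from subobjects to quotients. The shifts are weakly decreasing, so we obtain exact sequences
\[
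0\to S_i^{\oplus s_{k+1}}\to H_k(T_iX)\to T_iU_k\to0 .
\]
Since $\Hom(S_i,T_iU_k)=0$, the left-hand term is $\soc_iH_k(T_iX)$. The module $U_k$ is generic with label $\te_i^{*\max}b_k$. Theorem \ref{thm:KS} now shows that the label of $H_k(T_iX)$ is given by \eqref{eq:R}.
\end{proof}

\section{Simple modules and generic objects}\label{sec:simple}

From now on, $U_q'(\g)$ is a quantum affine algebra of any type, and $\dd$ is a complete duality datum of $\CO$. The category $\K$ is the one attached to the Cartan matrix of $\dd$. For a simple module $M$, we put
\[
\X_\dd(M)=\X_{\bb_\dd(M)}\in\Irr\K,
\]
and we omit $\dd$ when it is clear.

Let $\Orb$ be the set of data obtained from $\dd$ by the reflections $\mathscr S_i^{\pm1}$. A \emph{reflected root module} is a module $\D^kL_i'$, where $k\in\Z$ and $\{L_j'\}_{j\in I}\in\Orb$. Every affine cuspidal module of $\dd$ is of this form, because $\mathsf S'_m=\mathsf S_{m+1}$. If $\dd$ comes from a Q-datum, then the cuspidal modules of an adapted word are all the fundamental modules of $\CO$ \cite{KKOP24}.

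\begin{theorem}\label{thm:dict}\
\begin{enumerate}
\item The map $M\mapsto\X(M)$ is a bijection from the set of classes of simple modules in $\CO$ to $\Irr\K$, and $\X(\D M)=\X(M)[1]$.
\item $\X_{\mathscr S_i\dd}(M)=T_i\X_\dd(M)$. In particular, the numbers $\ext^n(\X(M),\X(N))$ and the simple module attached to $\X(M)*\X(N)$ are the same for all data in $\Orb$.
\item Let $L$ be a reflected root module. Then $\X(L)$ is the class of a spherical object, and every simple module $M$ satisfies
\begin{gather*}
\X(L\hc M)=\X(L)*\X(M),\qquad\X(M\hc L)=\X(M)*\X(L),\\
\de(L,M)=\ext^1\bigl(\X(L),\X(M)\bigr).
\end{gather*}
\end{enumerate}
\end{theorem}
\begin{proof}
(i) follows from Theorems \ref{thm:KP}(ii) and \ref{thm:comp}(ii).

(ii) follows from Lemma \ref{lem:refl} and Theorem \ref{thm:twist}.

(iii) By (ii), we may assume that $L=\D^kL_i$, so that $\X(L)=S_i[k]$. The formulas for the heads follow from Theorems \ref{thm:KP}(iii) and \ref{thm:crystal}. For the last formula, apply $\D^{-k}$ to reduce to $k=0$. Then compare Theorem \ref{thm:KP}(iv) with Proposition \ref{prop:S}(iii).
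\end{proof}

The complex of a simple module can therefore be built from its cuspidal decomposition. If $M$ is the head of $\mathsf S_{m_1}\otimes\cdots\otimes\mathsf S_{m_r}$ with $m_1\ge\dots\ge m_r$, then
\[
\X(M)=\X(\mathsf S_{m_1})*\bigl(\X(\mathsf S_{m_2})*(\cdots*\X(\mathsf S_{m_r}))\bigr).
\]
For a Q-datum and an adapted word, the factors are read off from the Drinfeld polynomials of $M$.

\begin{example}
In type $A_1^{(1)}$ there is one spherical object $S$, which corresponds to a two-dimensional module $L$. The generic element of $\Ext^1(S[1],S)$ is an isomorphism. So $S*S[1]=0$, in agreement with $L\hc\D L\simeq\mathbf 1$.

In the other order, $S[1]*S$ is the extension defined by the non-zero map $S\to S[2]$. It corresponds to the three-dimensional module $\D L\hc L$.
\end{example}

\section{Invariants of arbitrary simple modules}\label{sec:inv}

Let $M$ and $N$ be non-trivial simple modules in $\CO$. We set
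\[
d_k=\de(\D^kM,N),\qquad e_k=\ext^1\bigl(\X(M)[k],\X(N)\bigr)=\ext^{1-k}\bigl(\X(M),\X(N)\bigr).
\]
Neither sequence depends on the choice of a datum in $\Orb$. For $\dd'\in\Orb$, let $\lo_{\dd'}(M)$ and $\hi_{\dd'}(M)$ be the smallest and the largest $k$ with $\bb_{\dd'}(M)_k\ne\mathsf 1$. We use the conventions $\sup\emptyset=-\infty$ and $\inf\emptyset=+\infty$.

\begin{theorem}\label{thm:main}
For all non-trivial simple modules $M$ and $N$, the following hold.
\begin{enumerate}
\item We have
\[
\sup\{k\mid d_k\ne0\}=\sup\{k\mid e_k\ne0\}=1+\inf_{\dd'\in\Orb}\bigl(\hi_{\dd'}(N)-\lo_{\dd'}(M)\bigr).
\]
\item $\inf\{k\mid d_k\ne0\}=\inf\{k\mid e_k\ne0\}$.
\item $\sum_k(-1)^kd_k=\sum_k(-1)^ke_k$.
\end{enumerate}
In particular, if one of the two sequences has at most one non-zero term, then they are equal.
\end{theorem}

The proof uses two lemmas. Let $\dd'\in\Orb$, and put
\[
\bb=\bb_{\dd'}(M),\quad\bc=\bb_{\dd'}(N),\quad m=\lo_{\dd'}(M),\quad n=\hi_{\dd'}(N).
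\]
We call $n-m$ the \emph{overlap} of $\dd'$. We say that $\dd'$ is \emph{tight} if some $i\in I$ satisfies both $\ep_i^*(b_m)>0$ and $\ep_i(c_n)>0$.

\begin{lemma}\label{lem:bounds}\
\begin{enumerate}
\item $d_k=e_k=0$ for $k>n-m+1$.
\item If $\dd'$ is tight, then $d_k\ne0$ and $e_k\ne0$ for $k=n-m+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work with $\dd'=\{L_j\}$. Replacing $M$ and $N$ by iterated duals, we may assume that $m=n=0$. Let $X$ and $Y$ be independent representatives of $\X(M)$ and $\X(N)$.

(i) The module $M$ is a quotient of a product of modules $\D^a\mathcal L(b_a)$ with $a\ge0$. Similarly, $N$ is a quotient of a product of modules $\D^a\mathcal L(c_a)$ with $a\le0$. Theorem \ref{thm:KP}(i) and Proposition \ref{prop:inv} give $d_k=0$ for $k\ge2$.

On the other side, $e_k=\dim\Hom(X[k-1],Y)$. This vanishes for $k\ge2$ by the axioms of a t-structure.

(ii) We have $e_1=\dim\Hom(H_0(X),H_0(Y))$. Tightness gives a non-zero composite $H_0(X)\twoheadrightarrow S_i\hookrightarrow H_0(Y)$, so $e_1\ne0$.

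Let $\bb'$ be obtained from $\bb$ by replacing $b_0$ with $\te_i^*b_0$, and put $M'=\Phi_{\dd'}(\bb')$. Since $b'_{-1}=\mathsf 1$, we have $\tE_{i,-1}\bb'=\bb$. Thus $M\simeq M'\hc L_i$. By adjunction, the surjection $M'\otimes L_i\to M$ gives an embedding
\[
L_i\hookrightarrow\D M'\otimes M .
\]
Apply Proposition \ref{prop:inv}(iii) with $\D^{-1}N$ as the second argument. This yields
\[
\de(\D L_i,N)\le\de(\D^2M',N)+\de(\D M,N).
\]
The first term on the right vanishes by the argument in (i), since $b'_a=\mathsf 1$ for $a<0$. By Theorem \ref{thm:dict}(iii), the left-hand side is $\dim\Hom(S_i,Y)=\ep_i(c_0)>0$. Hence $d_1\ne0$.
\end{proof}

\begin{lemma}\label{lem:descent}
For every $\dd'\in\Orb$, there is a datum in $\Orb$ that either has a smaller overlap, or is tight with the same overlap.
\end{lemma}
\begin{proof}
Keep $m$ and $n$ fixed. Formula \eqref{eq:R} has the following two consequences for an arbitrary $\mathbf a\in\hB$.
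\begin{enumerate}[label=\rm(\alph*)]
\item If $a_k=\mathsf 1$ for all $k>n$, then the same holds for $\mathsf R_i\mathbf a$, and $\ep_i((\mathsf R_i\mathbf a)_n)=0$.
\item If $a_k=\mathsf 1$ for all $k<m$, and $\ep_i^*(a_m)=0$, then $(\mathsf R_i\mathbf a)_k=\mathsf 1$ for all $k<m$.
\end{enumerate}

Starting from $\dd'$, we repeat the following step. Here $\bb$ and $\bc$ denote the labels of $M$ and $N$ for the current datum.
\begin{itemize}
\item If $c_n=\mathsf 1$, stop.
\item Otherwise choose $i$ with $\ep_i(c_n)>0$. If $\ep_i^*(b_m)>0$, stop.
\item Otherwise apply $\mathscr S_i$.
\end{itemize}
By Lemma \ref{lem:refl}, (a) and (b), the label $\bb$ stays trivial below $m$ and the label $\bc$ stays trivial above $n$. So a stop of the first kind gives a smaller overlap. A stop of the second kind gives a tight datum with overlap $n-m$.

It remains to show that the process stops. By Theorem \ref{thm:twist}, the $\mathsf R_i$ satisfy the braid relations. So $\mathsf R_w$ is defined for each element $w$ of the Weyl group.

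Suppose that the reflections used so far form a reduced expression $w=s_{i_t}\cdots s_{i_1}$. The current label of $N$ is $\bc=\mathsf R_w\bb_{\dd'}(N)$. If $s_iw<w$, then $\mathsf R_w=\mathsf R_i\mathsf R_{s_iw}$, and (a) gives $\ep_i(c_n)=0$. Hence the next chosen $i$ satisfies $s_iw>w$. The word therefore stays reduced. Since the Weyl group is finite, the process stops.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) If the overlaps are not bounded below, then all $d_k$ and $e_k$ vanish by Lemma \ref{lem:bounds}(i). Otherwise, Lemma \ref{lem:descent} shows that the minimal overlap is attained by a tight datum. Lemma \ref{lem:bounds} then gives the result.

(ii) We have $d_k=\de(\D^{-k}N,M)$. By the $2$-Calabi--Yau property, $e_k=\ext^1(\X(N)[-k],\X(M))$. So (ii) follows from (i) for the pair $(N,M)$.

(iii) Let $\bb$ and $\bc$ be the labels of $M$ and $N$. The left-hand side is $\Lambda^\infty(M,N)$. The form $\Lambda^\infty$ is symmetric and additive, and it changes sign when $\D$ is applied to one argument. So Theorem \ref{thm:KP}(i) gives $\Lambda^\infty(M,N)=-(\wt\bb,\wt\bc)$.

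The right-hand side is the negative of the Euler form of $\X(M)$ and $\X(N)$. The Euler form takes the value $a_{ij}$ on $(S_i,S_j)$. Hence the right-hand side is also $-(\wt\bb,\wt\bc)$.
\end{proof}

\begin{corollary}\label{cor:unmixed}
For non-trivial simple modules $M$ and $N$, the following conditions are equivalent.
\begin{enumerate}[label=\rm(\alph*)]
\item The pair $(M,N)$ is strongly unmixed.
\item $\ext^r(\X(M),\X(N))=0$ for all $r\le0$.
\item $\hi_{\dd'}(N)<\lo_{\dd'}(M)$ for some $\dd'\in\Orb$.
\end{enumerate}
Under these conditions, we have the following.
\begin{enumerate}
\item $M\otimes N$ has a simple head, and $\X(M\hc N)=\X(M)*\X(N)$.
\item $M\otimes N$ is simple if and only if $\ext^1(\X(M),\X(N))=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
The equivalence is a restatement of Theorem \ref{thm:main}(i). By Theorem \ref{thm:dict}(ii), we may work with a datum as in (c). The labels of $M$ and $N$ then have disjoint supports. Let $\mathbf a\in\hB$ be their concatenation.

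(i) The module $M\otimes N$ is a quotient of $\mathsf P(\mathbf a)$. So its head is the simple module $Q=\Phi_{\dd'}(\mathbf a)$, which occurs in it only once.

Let $X\to X'\to Y$ be a triangle defining $\X(M)*\X(N)$. By (c), it is a truncation triangle for the standard t-structure. So $X'$ has label $\mathbf a$.

(ii) We have $d_k=e_k=0$ for $k\ge1$. By Theorem \ref{thm:main}(i), $e_0=0$ if and only if $d_0=0$. It remains to show that $M\otimes N$ is simple exactly when $d_0=0$.

Suppose that $M\otimes N$ is simple. Then $\mathbf r_{M,N}$ is injective, hence invertible. So $\mathbf r_{N,M}\circ\mathbf r_{M,N}\ne0$, and $d_0=0$.

Conversely, suppose that $d_0=0$, so that $M\otimes N\simeq N\otimes M$. By the proof of (i), the module $\D(N\otimes M)\simeq\D M\otimes\D N$ has head $\D Q$. So $N\otimes M$ has socle $Q$. Thus $Q$ is both the head and the socle of $M\otimes N$, and it occurs only once. Hence $M\otimes N\simeq Q$.
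\end{proof}

\begin{corollary}\label{cor:heart}
Every non-trivial simple module $M$ satisfies
\[
\max\{k\mid\de(\D^kM,M)\ne0\}=1+\min_{\dd'\in\Orb}\bigl(\hi_{\dd'}(M)-\lo_{\dd'}(M)\bigr).
\]
In particular, $M$ belongs to $\mathscr C_{\dd''}$ for some complete duality datum $\dd''$ if and only if $\de(\D^kM,M)=0$ for all $k\ge2$.
\end{corollary}
\begin{proof}
The formula is Theorem \ref{thm:main}(i) with $N=M$. The vanishing condition is necessary by Theorem \ref{thm:KP}(i). If it holds, then $\hi_{\dd'}(M)=\lo_{\dd'}(M)=m$ for some $\dd'\in\Orb$ and $m\in\Z$. So $M$ belongs to $\mathscr C_{\dd''}$ for the complete duality datum $\dd''=\D^m\dd'$.
\end{proof}

\end{document}
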